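\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[Small solutions of congruences]{Small solutions of congruences \\ in linearly many variables}
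\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schmidt proved that a system of homogeneous congruences modulo $m$ in sufficiently many variables has a nonzero solution of size $O(m^{1/2+\eps})$. We show that more than $2D/\eps^2$ variables suffice, where $D$ is the sum of the degrees. For fixed $\eps$ this determines the number of variables needed up to a constant factor, uniformly in the degrees and in the number of forms. There is no hypothesis on the forms or on the modulus. The proof replaces rank regularization by a procedure which cuts down minimal log canonical centers, and combines it with a stratified estimate for exponential sums over singular cones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $F_1,\dots,F_r\in\Z[x_1,\dots,x_n]$ be forms of positive degrees $\mathbf d=(d_1,\dots,d_r)$, and put $D=d_1+\dots+d_r$. For a positive integer $m$, consider the system
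\begin{equation}\label{eqn-system}
F_1(x)\equiv\dots\equiv F_r(x)\equiv 0 \pmod m .
\end{equation}
If $m$ is prime and $n>D$, the Chevalley--Warning theorem provides a nontrivial solution. It is a classical problem to find a solution $x\ne0$ for which $|x|=\max_i|x_i|$ is small. The form $x_1^2+\dots+x_n^2$ shows that one cannot do better than $m^{1/2}$, however large $n$ is.

Schmidt \cite{Sch85} proved that this barrier can be approached. For $0<\eps<1/2$ there is a least integer $s(\mathbf d,\eps)$ such that, when $n\ge s(\mathbf d,\eps)$, every system \eqref{eqn-system} has a solution with $0<|x|\ll m^{1/2+\eps}$, the implied constant being independent of $m$ and of the coefficients. This leaves the problem of how $s(\mathbf d,\eps)$ grows with $\mathbf d$. As far as we know, all earlier bounds valid for arbitrary forms are at least exponential in the degree, even for one form and a prime modulus (see \S\ref{sect-background}). We show that the growth is linear in $D$, as in the Chevalley--Warning theorem.

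\subsection{Main results}

\subsubsection{Small solutions}

\begin{theorem}[Theorem \ref{thm-small}]\label{main-small}
Let $0<\eps<1/2$ and $n>2D/\eps^2$. For every $m\ge1$, the system \eqref{eqn-system} has a solution $x\in\Z^n$ with
$$0<|x|\le C(D,\eps)\,m^{1/2+\eps}.$$
\end{theorem}

Norm forms give a lower bound of the same order in $D$ (Example \ref{ex-lower}), so that
\begin{equation}\label{eqn-two-sided}
\frac{2D}{1+2\eps}\ \le\ s(\mathbf d,\eps)\ \le\ \frac{2D}{\eps^2}+1 .
\end{equation}
Theorem \ref{main-small} is deduced from the next two results. The first produces irreducible cones inside the zero set of the forms modulo each prime, and the second finds small points on such cones.

\subsubsection{Cutting cones}
A \emph{cone} in $\A^n$ over a perfect field $k$ is the zero set in $\overline k{}^n$ of a collection of forms of positive degree with coefficients in $k$. It has \emph{complexity at most $M$} if the forms can be chosen of degree at most $M$. Irreducibility always means irreducibility over $\overline k$.

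\begin{theorem}[Theorem \ref{thm-admissible}]\label{main-cut}
Fix $n\ge2$ and $d\ge1$. For every prime $p>p_0(n,d)$ there is a set $\mathscr A_p$ of pairs $(Z,\delta)$, where $Z\subset\A^n$ is an irreducible cone over $\F_p$ of complexity at most $2^n$ and $\delta\ge0$ is an integer, with the following properties.
\begin{enumerate}
\item $(\A^n,0)\in\mathscr A_p$.
\item If $(Z,\delta)\in\mathscr A_p$, then $\codim Z\le\delta$.
\item Let $(Z,\delta)\in\mathscr A_p$. Let $Y\not\supset Z$ be defined over $\F_p$, either by any number of forms of degree $e=1$ or by one form of degree $e\le d$. Put $c=\dim Z-\dim(Z\cap Y)$. Then $(Z',\delta+ec)\in\mathscr A_p$ for some $Z'\subset Z\cap Y$.
\end{enumerate}
\end{theorem}

The point of (3) is that a linear subspace is charged only for the amount by which it lowers the dimension of $Z$. Let $\langle Z\rangle$ be the linear span of $Z$. By (2), the integer $\delta-\codim\langle Z\rangle$ is nonnegative. Cutting by a linear subspace of $\langle Z\rangle$ never increases it, and lowers it by at least the excess dimension of the intersection. So the total excess that can occur is at most $D$. This is the source of the linear bound.

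\subsubsection{Points in cubes}
Let $0<\theta<1$. We call a cone $Z\subset\A^N$ over $\F_p$ \emph{$\theta$-transverse} if it is irreducible and
\begin{equation}\label{eqn-transverse}
\dim(Z\cap L)\le\dim Z-(1-\theta)\codim L
\end{equation}
for every linear subspace $L\subset\A^N$ defined over $\F_p$.

\begin{theorem}[Theorem \ref{thm-cubes}]\label{main-cubes}
Fix $N,M\ge1$, $0<\theta<1$ and $(1+\theta)/2<\beta<1$. There are constants $p_1,C_1$ with the following property. Let $a$ be a product of distinct primes larger than $p_1$, and for each $p\mid a$ let $Z_p\subset\A^N$ be a $\theta$-transverse cone over $\F_p$ of complexity at most $M$. Then every translate of $[0,C_1a^\beta]^N$ contains an integer point which lies on $Z_p$ modulo $p$ for all $p\mid a$.
\end{theorem}

The cones may have arbitrary singularities and need not be complete intersections. Informally, if the Fourier transform of $Z_p$ is large along a variety $W$, then $Z_p$ has a large intersection with the annihilator of a tangent space of $W$, and \eqref{eqn-transverse} limits this.

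\begin{remark}
We do not determine the dependence of $s(\mathbf d,\eps)$ on $\eps$, and we do not know whether the exponent $1/2$ itself can be reached with $O(D)$ variables. The constant $C(D,\eps)$ is not made explicit.
\end{remark}

\subsection{Background}\label{sect-background}
The exponent $1/2+\eps$ was obtained for one quadratic form by Schinzel--Schlickewei--Schmidt \cite{SSS}; see \cite{HB} for sharper results in that case. Quadratic and quartic congruences were treated by Baker \cite{Bak80}, and arbitrary degrees by Schmidt \cite{Sch84,Sch85}. If all degrees are odd, the barrier $1/2$ disappears when the number of variables is large enough \cite{Sch80}. A general reference is \cite{Bak86}.

\subsubsection{Regularization}
The usual way to treat singular systems is to replace each form of small rank by forms of lower degree, and to repeat this until Weyl differencing applies. Differencing costs a factor exponential in the degree, and the repetition costs much more. Lampert--Ziegler \cite{LZ} found a regularization which is polynomial in the number of forms when the degree is fixed. For cubic systems, Dietmann--Wooley \cite{DW} pass to linear subspaces without lowering the ratio of variables to forms. We also pass to linear subspaces at a proportional cost, but we use no notion of rank and no induction on the degree.

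\subsubsection{Log canonical centers}
The use of log canonical singularities to find geometrically irreducible subvarieties of hypersurfaces of low degree is due to Koll\'ar \cite{Kol}. Cutting down a minimal center at a cost governed by its dimension is the method of Angehrn--Siu \cite{AS}, Helmke \cite{Hel} and Kawamata \cite{Kaw97} for Fujita's conjecture. The inequality behind Theorem \ref{main-cut} (2) is a form of the bound of de Fernex--Ein--Musta\c{t}\u{a} \cite{dFEM} for homogeneous ideals.

\subsubsection{Exponential sums}
Stratified estimates for Fourier transforms of varieties were established by Katz--Laumon \cite{KL} and Fouvry--Katz \cite{FK}, and applied to points in small boxes in \cite{Fou,FK}. The relation between sums over cones and projective duality was developed by Brylinski \cite{Bry}, and estimates in terms of the dimension of a singular locus are found in \cite{Kat}. Proposition \ref{prop-strata} combines these ideas in the form that we need.

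\section{Geometric results}

\subsection{Minimal log canonical centers}

\subsubsection{Notations}
Let $k$ be a perfect field. The span $\langle Z\rangle$ of a cone over $k$ is Galois-stable, hence defined over $k$. The \emph{degree} of a closed subset of $\overline k{}^n$ is the sum of the degrees of its irreducible components. We use three standard facts \cite{Hei}. A closed set of degree $\Delta$ is the zero set of polynomials of degree at most $\Delta$. The zero set of polynomials of degree at most $\Delta$ has degree at most $\Delta^n$. Passing to the closure of a linear image does not increase the degree.

\subsubsection{Weighted ideals}
\textit{Until \S\ref{sect-admissible} we assume that $k$ has characteristic zero and that $n\ge2$.}

A \emph{weighted ideal} is a formal product $\fa=\prod_j\fa_j^{c_j}$, possibly empty, where $c_j\in\Q_{\ge0}$ and $\fa_j\subset k[x_1,\dots,x_n]$ is a nonzero ideal generated by forms of a single degree $e_j\ge1$. Put $\deg\fa=\sum_j c_je_j$. If $X\to\A^n_{\overline k}$ is a proper birational morphism with $X$ smooth and $E\subset X$ is a prime divisor, the log discrepancy of $E$ is
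$$a(E,\fa)=1+\ord_E K_{X/\A^n}-\sum_jc_j\ord_E\fa_j .$$
The image of $E$ in $\A^n$ is its \emph{center}. We say that $\fa$ is \emph{log canonical} (lc) if $a(E,\fa)\ge0$ for all $E$.

Suppose that $\fa$ is lc. For an irreducible closed set $W\subsetneq\A^n$, let $\mld(W)$ be the least value of $a(E,\fa)$ over the divisors with center $W$. The minimum exists because these values have bounded denominators. Put $\mld(\A^n)=0$. An \emph{lc center} is a $W$ with $\mld(W)=0$; in particular $\A^n$ counts as one. We use the following results.
\begin{enumerate}
\item[(F1)] There are finitely many lc centers, and every irreducible component of the intersection of two lc centers is an lc center \cite[Proposition 1.5]{Kaw97}.
\item[(F2)] An lc center which is minimal for inclusion is normal with rational singularities \cite{Kaw98}, \cite[Theorem 7.2]{FG}.
\item[(F3)] For a general closed point $x\in W$ we have $\mld(x)=\mld(W)+\dim W$. This is read off from a log resolution \cite[\S2]{Amb}.
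\item[(F4)] The function $x\mapsto\mld(x)$ on closed points is lower semicontinuous, because $\A^n$ is smooth \cite{EMY}.
\end{enumerate}
They hold over $\overline k$ by the Lefschetz principle. The references for (F1) and (F2) use $\Q$-divisors. To pass to that setting, choose an integer $q>\max c_j$ and replace $\fa_j^{c_j}$ by $c_j/q$ times the sum of the divisors of $q$ general forms of degree $e_j$ in $\fa_j$. By Bertini's theorem on a log resolution, the resulting pair is lc and has the same lc centers.

\begin{lem}\label{lem-center}
Let $\fa$ be an lc weighted ideal. There is an lc center $Z=Z(\fa)$ contained in all the others, and it has the following properties.
\begin{enumerate}
\item $Z$ is an irreducible cone over $k$ of complexity at most $2^n$.
\item $\mld(W)\le\dim Z-\dim W$ for every irreducible closed $W\subset Z$.
\item $\codim Z\le\deg\fa$.
\end{enumerate}
\end{lem}

\begin{proof}
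The scaling action of $\mathbb G_m$ permutes the finitely many lc centers. As $\mathbb G_m$ is connected it preserves each of them, so they all contain the origin. By (F1), a minimal one is therefore contained in all the others. This center $Z$ is unique, hence stable under $\operatorname{Gal}(\overline k/k)$.

(1) Put $z=\dim Z$. We may assume $0<z<n$. By (F2), the graded coordinate ring of $Z$ over $\overline k$ is Cohen--Macaulay with negative $a$-invariant \cite{Fle}. Its quotient by $z$ general linear forms therefore has length $\deg Z$ and vanishes in degrees at least $z$. This quotient is generated by $n-z$ linear forms, so $\deg Z\le\binom{n-1}{z-1}\le2^n$, as in \cite{Hel}. Thus the forms of degree at most $2^n$ vanishing on $Z$ cut it out. By Galois descent they are spanned by forms over $k$.

(2) By (F3), $\mld(x)=\dim Z$ for general $x\in Z$. By (F4), $\mld(x)\le\dim Z$ for all $x\in Z$. Now apply (F3) to $W$.

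(3) We may assume $\deg\fa<n$. Let $X$ be the blow-up of $\A^n$ at the origin. It is a line bundle over $\PP^{n-1}$, and the exceptional divisor $E_0$ is the zero section. Since $\fa_j$ is generated in degree $e_j$, we have $\fa_j\mathcal O_X=\mathcal O_X(-e_jE_0)\cdot\fa_j'$, where $\fa_j'$ is pulled back from an ideal sheaf on $\PP^{n-1}$. The weighted product of these sheaves on $\PP^{n-1}$ is lc, because $\A^n\setminus\{0\}\to\PP^{n-1}$ is smooth and surjective. Pulling back a log resolution from $\PP^{n-1}$ shows that $\fa'=\mathcal O_X(-E_0)\prod_j(\fa_j')^{c_j}$ is lc on $X$. Let $E$ be a divisor with center $\{0\}$, so that $\ord_EE_0\ge1$. Since $K_{X/\A^n}=(n-1)E_0$, its log discrepancy $a_X(E,\fa')$ over $X$ satisfies
$$a(E,\fa)=a_X(E,\fa')+(n-\deg\fa)\ord_EE_0\ge n-\deg\fa .$$
By (2) we conclude that $n-\deg\fa\le\mld(0)\le\dim Z$.
\end{proof}

\begin{lem}\label{lem-cut}
Let $\fa$ be an lc weighted ideal and $Z=Z(\fa)$. Let $\fb$ be an ideal generated by forms of degree $e\ge1$ over $k$, whose zero set $Y$ does not contain $Z$. Put $c=\dim Z-\dim(Z\cap Y)$. Then there is a rational number $\gamma\in[0,c]$ such that $\fa\fb^\gamma$ is lc and $Z(\fa\fb^\gamma)\subset Z\cap Y$.
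\end{lem}

\begin{proof}
Let $\gamma$ be the infimum of $a(E,\fa)/\ord_E\fb$ over the divisors $E$ with $\ord_E\fb>0$. It is attained on a common log resolution of $\fa$ and $\fb$. Hence $\gamma$ is rational, $\fa\fb^\gamma$ is lc, and $\fa\fb^\gamma$ has an lc center inside $Y$. Every divisor with center $Z$ has $\ord_E\fb=0$, so $Z$ is still an lc center of $\fa\fb^\gamma$. It follows that $Z(\fa\fb^\gamma)\subset Z\cap Y$.

Let $W$ be a component of $Z\cap Y$ of largest dimension. By Lemma \ref{lem-center} (2), some divisor $E$ with center $W$ has $a(E,\fa)\le c$. Since $\ord_E\fb\ge1$, we get $\gamma\le c$.
\end{proof}

\subsubsection{Admissible pairs}\label{sect-admissible}
Now let $k$ be any perfect field, and fix $n\ge2$ and $d\ge1$. Let $Z\subset\A^n$ be an irreducible cone over $k$ of complexity at most $2^n$, and let $\delta\ge0$ be an integer. By induction on $\dim Z$, we call $(Z,\delta)$ \emph{admissible} if the following two conditions hold.
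\begin{enumerate}
\item[(A1)] $\codim Z\le\delta$.
\item[(A2)] Let $Y\not\supset Z$ be a cone over $k$ defined either by forms of degree $e=1$ or by one form of degree $e\le d$, and put $c=\dim Z-\dim(Z\cap Y)$. Then there is an admissible pair $(Z',\delta+ec)$ with $Z'\subset Z\cap Y$.
\end{enumerate}
The induction makes sense because $\dim Z'<\dim Z$ in (A2).

\begin{theorem}\label{thm-admissible}
The pair $(\A^n,0)$ is admissible if the characteristic of $k$ is zero or larger than a constant $p_0(n,d)$. In particular, Theorem \ref{main-cut} holds with $\mathscr A_p$ the set of admissible pairs over $\F_p$.
\end{theorem}

\begin{proof}
In characteristic zero, we claim that $(Z(\fa),\delta)$ is admissible whenever $\fa$ is lc and $\deg\fa\le\delta$. Condition (A1) is Lemma \ref{lem-center} (3). Condition (A2) follows from Lemma \ref{lem-cut} and induction on $\dim Z(\fa)$, since $\deg(\fa\fb^\gamma)\le\delta+ec$. The empty product gives the pair $(\A^n,0)$.

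A cone of complexity at most $2^n$ is defined by a bounded number of forms of degree $2^n$. The same is true of the cones $Y$ in (A2), with degree $e$. Irreducibility over $\overline k$, dimension and inclusion are conditions on the coefficients which are constructible over $\Z$ \cite[\S9]{EGA}. By induction on $z$, for fixed $z$ and $\delta$ the condition ``$\dim Z\le z$ and $(Z,\delta)$ is admissible'' is therefore given by a first-order formula in the coefficients, independent of $k$. So the admissibility of $(\A^n,0)$ is expressed by one sentence in the language of rings. It holds in every field of characteristic zero. By the compactness theorem it holds in every field of sufficiently large characteristic.
\end{proof}

\subsection{Hyperplane sections of cones}
\textit{In this subsection we work over $\C$.} Let $Z\subset\C^N$ be a cone and let $P\subset\PP^{N-1}$ be its projectivization. We identify $\C^N$ with its dual by the pairing $w\cdot x=\sum w_ix_i$. For $w\ne0$, let $H_w\subset\PP^{N-1}$ be the hyperplane $w\cdot x=0$, let $j_w$ be the inclusion of its complement, and put
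$$\mathcal F_w=(Rj_{w*}\Q)|_P .$$

\begin{lem}\label{lem-vanishing}
Let $W\subset\C^N\setminus\{0\}$ be a smooth locally closed subvariety. For all $w$ in a dense open subset of $W$,
$$H^i(P,\mathcal F_w)=0\qquad\text{for }\ i\ge\dim Z+\dim\bigl(Z\cap(T_wW)^\perp\bigr).$$
\end{lem}

\begin{proof}
We first locate the points where $H_w$ is tangent to $P$, by the classical biduality argument. Choose an algebraic Whitney stratification $P=\bigsqcup P_\alpha$, and let $Z_\alpha\subset Z\setminus\{0\}$ be the preimage of $P_\alpha$. Put
$$I_\alpha=\{(x,w)\in Z_\alpha\times W:\ w\perp T_xZ_\alpha\}.$$
Since $x\in T_xZ_\alpha$, the function $w\cdot x$ vanishes on $I_\alpha$. Partition each $I_\alpha$ into finitely many smooth locally closed pieces. By generic smoothness, for general $w\in W$ every piece is submersive over $W$ at all of its points above $w$. Fix such a $w$. If $(x,w)\in I_\alpha$, any $\dot w\in T_wW$ lifts to a tangent vector $(\dot x,\dot w)$ of the piece through $(x,w)$. As $\dot x\in T_xZ_\alpha$, differentiating gives
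$$0=\dot w\cdot x+w\cdot\dot x=\dot w\cdot x .$$
Hence $H_w$ is transverse to all strata outside the projectivization $\Sigma$ of $Z\cap(T_wW)^\perp$.

Put $z=\dim Z$ and $b=\dim(Z\cap(T_wW)^\perp)$. Let $j\colon P\setminus H_w\to P$ be the inclusion, and complete the base change map to a distinguished triangle
$$\mathcal F_w\longrightarrow Rj_*\Q\longrightarrow\mathcal C\longrightarrow\mathcal F_w[1].$$
The base change map is an isomorphism off $H_w$. It is also an isomorphism where $H_w$ is transverse to the strata, since there $H_w$ is non-characteristic for $\Q_P$ \cite[Proposition 5.4.13]{KS}. So $\mathcal C$ is supported on $\Sigma$. This set has dimension $b-1$, and is empty if $b=0$.

The morphism $j$ is affine, so Artin's theorem \cite[\S4.1]{BBD} gives $\dim\supp R^qj_*\Q\le z-1-q$. The complex $\mathcal F_w[1]$ has cohomology sheaves only in degrees $-1$ and $0$, and $\dim P=z-1$. Hence every nonzero $\mathcal H^q(\mathcal C)$ satisfies
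$$\dim\supp\mathcal H^q(\mathcal C)\le\min(z-1-q,\ b-1).$$
A constructible sheaf has no cohomology above twice the dimension of its support. So $H^u(P,\mathcal H^q(\mathcal C))\ne0$ forces $u\le(z-1-q)+(b-1)$, and $H^i(P,\mathcal C)=0$ for $i\ge z+b-1$. Also $H^i(P\setminus H_w,\Q)=0$ for $i\ge z$, because $P\setminus H_w$ is affine. The lemma follows from the exact sequence
$$H^{i-1}(P,\mathcal C)\longrightarrow H^i(P,\mathcal F_w)\longrightarrow H^i(P\setminus H_w,\Q).\qedhere$$
\end{proof}

\section{Applications to congruences}
\textit{From now on we write $e_q(u)=\exp(2\pi iu/q)$, and $\omega(a)$ is the number of prime factors of $a$.} Recall that $C^{\omega(a)}=a^{o(1)}$ as $a\to\infty$, for any fixed $C\ge1$.

\subsection{Points of cones in cubes}

\subsubsection{Exponential sums}

\begin{prop}\label{prop-strata}
Fix $N,M\ge1$. There is a constant $C$ with the following property. Let $p>C$ be prime and let $Z\subset\A^N$ be a cone over $\F_p$ of complexity at most $M$. Then $\A^N\setminus\{0\}$ is a union of at most $C$ smooth locally closed $\F_p$-subvarieties $W$, each of pure positive dimension and with closure of degree at most $C$, such that for $w\in W(\F_p)$,
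\begin{equation}\label{eqn-sum-bound}
\Bigl|\sum_{x\in Z(\F_p)}e_p(w\cdot x)\Bigr|\le C\,p^{\frac12\dim Z+\frac12\dim(Z\cap(T_wW)^\perp)} .
\end{equation}
\end{prop}

\begin{proof}
Fix a prime $\ell$. Let $S$ be the affine space over $\Z[1/\ell]$ parametrizing $\binom{M+N-1}{M}$-tuples of forms of degree $M$. Write $Z_s$ for the cone defined by a point $s$ and $P_s$ for its projectivization, and let $\mathcal P\subset\PP^{N-1}_S$ be the universal family. For $p\neq\ell$, every cone in the statement is $Z_s$ for some $s\in S(\F_p)$.

Let $\check\PP$ be the dual projective space over $\Z[1/\ell]$, and let $j$ be the inclusion of the complement of the universal hyperplane in $\PP^{N-1}\times\check\PP$. Pull $Rj_*\Q_\ell$ back to $\mathcal P\times\check\PP$ and push it forward to $S\times\check\PP$. This gives a constructible complex $\mathcal K$. The universal hyperplane is a divisor which is smooth over $\check\PP$. By relative purity and proper base change, the stalk of $\mathcal K$ at a complex point $(s,[w])$ is $R\Gamma(P_s,\mathcal F_w)\otimes\Q_\ell$, and at any geometric point there is a long exact sequence
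$$\cdots\to H^i(P_s,\Q_\ell)\to\mathcal H^i(\mathcal K)_{(s,[w])}\to H^{i-1}(P_s\cap H_w,\Q_\ell)(-1)\to\cdots .$$
At an $\F_p$-point, the Frobenius eigenvalues on $\mathcal H^i(\mathcal K)$ therefore have absolute value at most $p^{(i+1)/2}$ \cite[\S3.3]{Del}. Summing over each line in $Z_s$ and applying the Grothendieck trace formula gives
\begin{equation}\label{eqn-trace}
\begin{aligned}
\sum_{x\in Z_s(\F_p)}e_p(w\cdot x)&=1+p\,\#(P_s\cap H_w)(\F_p)-\#P_s(\F_p)\\
&=1-\sum_i(-1)^i\operatorname{Tr}\bigl(\operatorname{Frob},\mathcal H^i(\mathcal K)_{(s,[w])}\bigr).
\end{aligned}
\end{equation}

Let $\mathcal W\subset S\times\check\PP$ be an integral closed subscheme whose generic point has characteristic zero. By generic smoothness and constructibility, it has a dense open subscheme $\mathcal W^\circ$ with the following properties. It is smooth over the reduced closure of its image in $S$, and the sheaves $\mathcal H^i(\mathcal K)$ are lisse on it. Moreover, if $W_s\subset\A^N\setminus\{0\}$ is the preimage of the fiber $\mathcal W^\circ_s$, then
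$$z=\dim Z_s\qquad\text{and}\qquad b=\dim\bigl(Z_s\cap(T_wW_s)^\perp\bigr)$$
are constant on $\mathcal W^\circ$.

Choose $s\in S(\C)$ with $W_s$ nonempty. Lemma \ref{lem-vanishing} shows that for $i\ge z+b$ the sheaf $\mathcal H^i(\mathcal K)$ vanishes at some point of $\mathcal W^\circ$. As $\mathcal W^\circ$ is connected, it vanishes on all of $\mathcal W^\circ$. By \eqref{eqn-trace}, the estimate \eqref{eqn-sum-bound} holds at every $\F_p$-point of $\mathcal W^\circ$, with a constant depending only on the ranks of the $\mathcal H^i(\mathcal K)$.

By Noetherian induction, $S\times\check\PP$ is covered by finitely many such $\mathcal W^\circ$ together with its fibers over finitely many primes. We exclude these primes. The nonempty $W_s$ are smooth of pure positive dimension. Their closures have bounded degree, because the components of the closure of $\mathcal W_s^\circ$ are components of $\mathcal W_s$, which is defined by equations of bounded degree.
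\end{proof}

\subsubsection{Triangular sets}
Let $k$ be a field and $I\subset\{1,\dots,N\}$. We call a set $A\subset k^N$ \emph{$(I,C)$-triangular} if, for each $i\notin I$, the points of $A$ with given first $i-1$ coordinates have at most $C$ different $i$-th coordinates. This property passes to subsets.

\begin{lem}\label{lem-triangular}
Let $W\subset\overline k{}^N$ be closed, of dimension at most $j$ and degree at most $\Delta$. Then $W$ is a union of at most $C(N,\Delta)$ sets, each of which is $(I,C(N,\Delta))$-triangular for some $I$ with $|I|\le j$.
\end{lem}

\begin{proof}
We induct on $N$, the case $N=0$ being trivial. Let $\pi$ forget the last coordinate. Let $W'$ be the set of points whose whole fiber under $\pi$ lies in $W$, and let $W''$ be the closure of $\pi(W)$. Choose equations for $W$ of degree at most $\Delta$, viewed as polynomials in the last coordinate. Then $W'$ is the zero set of their coefficients, and the fibers of $W$ outside $W'$ have at most $\Delta$ points. So $W'$ and $W''$ have bounded degree, $\dim W''\le j$, and $W'$ is empty or has dimension at most $j-1$. Decompose both by induction. A piece $A$ of $W'$ with index set $I$ gives the piece $\pi^{-1}(A)$ with index set $I\cup\{N\}$. A piece $A$ of $W''$ with index set $I$ gives the piece $W\cap\pi^{-1}(A\setminus W')$ with index set $I$.
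\end{proof}

\subsubsection{Transverse cones}

\begin{theorem}\label{thm-cubes}
Fix $N,M\ge1$, $0<\theta<1$ and $(1+\theta)/2<\beta<1$. There are constants $p_1,C_1$ with the following property. Let $a$ be a product of distinct primes larger than $p_1$, and for each $p\mid a$ let $Z_p\subset\A^N$ be a $\theta$-transverse cone over $\F_p$ of complexity at most $M$. Then every translate of $[0,C_1a^\beta]^N$ contains an integer point which lies on $Z_p$ modulo $p$ for all $p\mid a$.
\end{theorem}

\begin{proof}
All constants and $o(1)$ terms depend only on $N,M,\theta,\beta$. A cube of side $a$ contains a point of $a\Z^N$, so we may assume that $a$ is large. Put
$$\mu_p(w)=\frac1{\#Z_p(\F_p)}\sum_{x\in Z_p(\F_p)}e_p(w\cdot x).$$
Since $Z_p$ is irreducible of bounded complexity, we have $\#Z_p(\F_p)\ge\frac12p^{\dim Z_p}$ for $p_1$ large \cite{LW}. If $W$ is a variety of dimension $j$ from Proposition \ref{prop-strata} and $w\in W(\F_p)$, then $(T_wW)^\perp$ is a subspace of codimension $j$ defined over $\F_p$. So \eqref{eqn-sum-bound} and \eqref{eqn-transverse} give
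\begin{equation}\label{eqn-decay}
|\mu_p(w)|\le Cp^{-(1-\theta)j/2}.
\end{equation}
By Lemma \ref{lem-triangular}, after enlarging $C$ we can cover $\F_p^N$ by at most $C$ \emph{pieces}. Each piece carries a label $j$, satisfies \eqref{eqn-decay}, and is $(I,C)$-triangular for some $I$ with $|I|\le j$. The only piece with label $0$ is $\{0\}$.

Put $B=a^\beta$, $h=1-\beta$ and $H=a/B=a^h$. Then $\eta=(1-\theta)/2-h$ is positive. Given $c\in\R^N$, let
$$\phi(y)=\prod_{i=1}^N\max\bigl(0,1-|y_i-c_i|/B\bigr),\qquad \rho(\xi)=\prod_{i=1}^N\min\bigl(1,H^2/\xi_i^2\bigr).$$
The Fourier transform of $\phi$ satisfies $\widehat\phi(0)=B^N$ and $|\widehat\phi(\xi/a)|\le B^N\rho(\xi)$. Let $\mathcal Z\subset\Z^N$ be the set of points which lie on every $Z_p$. Each $\mu_p$ is invariant under scaling by $\F_p^\times$, so Poisson summation and the Chinese remainder theorem give
$$\sum_{y\in\mathcal Z}\phi(y)=\prod_{p\mid a}\frac{\#Z_p(\F_p)}{p^N}\cdot\sum_{\xi\in\Z^N}\widehat\phi(\xi/a)\prod_{p\mid a}\mu_p(\xi).$$
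As $\phi$ is supported in a cube of side $2B$, it suffices to prove that
\begin{equation}\label{eqn-goal}
\sum_{\xi\ne0}\rho(\xi)\prod_{p\mid a}|\mu_p(\xi)|<1 .
\end{equation}

First consider the $\xi$ for which $g=\gcd(a,\xi_1,\dots,\xi_N)\ge a^{1/2}$. Here $g>H$, so the sum of $\rho$ over $g\Z^N\setminus\{0\}$ is $O(H^2/g^2)$. Summing over $g\mid a$, these $\xi$ contribute at most $a^{2h-1+o(1)}$ to \eqref{eqn-goal}.

For each remaining $\xi$ and each $p\mid a$, choose a piece $A_p$ containing $\xi\bmod p$, with label $j_p$ and index set $I_p$. Since $j_p\ge1$ for $p\nmid g$, we have
$$J:=\prod_{p\mid a}p^{j_p}\ge a/g>a^{1/2}.$$
There are at most $C^{\omega(a)}$ families $(A_p)$, and we fix one with $J>a^{1/2}$. Let $u_i$ be the product of the primes $p\mid a$ with $i\in I_p$, so that $u_1\cdots u_N\le J$. Among the $\xi$ which reduce into every $A_p$, fixing $\xi_1,\dots,\xi_{i-1}$ confines $\xi_i$ to at most $C^{\omega(a)}$ residue classes modulo $a/u_i$. The sum of $\min(1,H^2/\xi_i^2)$ over one such class is
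$$\ll1+Hu_i/a=1+u_ia^{h-1}\le2u_i^h,$$
because $1\le u_i\le a$. Summing over $\xi_N,\dots,\xi_1$ in this order, the total $\rho$-weight of these $\xi$ is at most $a^{o(1)}J^h$. By \eqref{eqn-decay}, they contribute at most
$$a^{o(1)}J^{h-(1-\theta)/2}=a^{o(1)}J^{-\eta}\le a^{-\eta/2+o(1)}.$$
Thus the left side of \eqref{eqn-goal} is at most $a^{2h-1+o(1)}+a^{-\eta/2+o(1)}$, which tends to zero.
\end{proof}

\subsection{Choice of the cones}
We return to the system \eqref{eqn-system}, with $n\ge2$. Let $D_1$ be the number of linear forms among the $F_i$, and let $\Lambda_0\subset\Z^n$ be the lattice on which they vanish modulo $m$. Its index is at most $m^{D_1}$. For a prime $p$, let $X_p\subset\A^n$ be the cone over $\F_p$ defined by the reductions of the nonlinear $F_i$.

We need cones inside the $X_p$ which are transverse within their spans. We also need these spans to be generated by short integer vectors, the same ones for all $p$. One extremal choice achieves both. For $R>0$ and a lattice $\Lambda\subset\Z^n$, let $\nu(\Lambda)$ be the number of $x\in\Lambda$ with $|x|\le R$.

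\begin{lem}\label{lem-lattice}
For lattices $\Lambda'\subset\Lambda$ of finite index in $\Z^n$, we have
$$\nu(\Lambda)\ge\frac{R^n}{[\Z^n:\Lambda]}\qquad\text{and}\qquad\nu(\Lambda')\ge\frac{\nu(\Lambda)}{2^n[\Lambda:\Lambda']}.$$
\end{lem}

\begin{proof}
The cube $[0,R]^n$ has at least $R^n$ integer points. Take the coset of $\Lambda$ containing the most of them, and subtract one of those points from each. This gives the first inequality. For the second, cover $[-R,R]^n$ by $2^n$ cubes of side $R$. Sort the points counted by $\nu(\Lambda)$ according to their cube and their coset of $\Lambda'$, and take differences in the largest class.
\end{proof}

\begin{prop}\label{prop-choice}
Let $0<\theta<1$ and $K>1/\theta$. There is a constant $p_2=p_2(n,D,\theta,K)$ with the following property. Let $a\mid m$ be a product of distinct primes larger than $p_2$. Then there are
\begin{enumerate}
\item linearly independent $v_1,\dots,v_N\in\Lambda_0$, with $1\le N\le n$ and $|v_i|\le2n\,m^{KD/n}$, and
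\item for each $p\mid a$, a $\theta$-transverse cone $\widetilde Z_p\subset\A^N$ over $\F_p$ of complexity at most $2^n$,
\end{enumerate}
such that $y\mapsto\sum y_iv_i$ maps each $\widetilde Z_p$ into $X_p$.
\end{prop}

\begin{proof}
We use admissible pairs with $d=D$. Choose $p_2\ge p_0(n,D)$ with $p_2^{K\theta-1}>2^n$, and put $R=2m^{KD/n}$.

A \emph{configuration} consists of an admissible pair $(Z_p,\delta_p)$ over $\F_p$ with $Z_p\subset X_p$, for each $p\mid a$. Put $V_p=\langle Z_p\rangle$ and $\kappa_p=\delta_p-\codim V_p$. By (A1) we have $\kappa_p\ge0$. Define
$$\Lambda=\{x\in\Lambda_0:\ x\bmod p\in V_p\text{ for all }p\mid a\},\qquad \Phi=\nu(\Lambda)\prod_{p\mid a}p^{-K\kappa_p}.$$

To construct a configuration, start from $(\A^n,0)$, which is admissible by Theorem \ref{thm-admissible}. Apply (A2) to the nonlinear $F_i$ in turn, skipping any which vanishes on the current cone. Each step has $c=1$, so we end with $\delta_p\le D-D_1$. Since $K>1$, Lemma \ref{lem-lattice} gives
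$$\Phi\ge R^nm^{-D_1}\prod_{p\mid a}p^{-\codim V_p-K\kappa_p}\ge R^nm^{-D_1}\prod_{p\mid a}p^{-K\delta_p}\ge R^nm^{-KD}=2^n .$$
There are finitely many possible cones, and $\Phi$ decreases with each $\delta_p$. So $\Phi$ attains a maximum. Among the maximizing configurations, fix one for which $\sum_p\dim Z_p$ is least. It has $\nu(\Lambda)\ge\Phi>1$. Hence the group $\Gamma$ generated by the $x\in\Lambda$ with $|x|\le R$ is nonzero.

Fix $p\mid a$ and a subspace $L\subsetneq V_p$ defined over $\F_p$. Put
$$j=\dim V_p-\dim L,\qquad c=\dim Z_p-\dim(Z_p\cap L).$$
Since $Z_p\cap L$ is nonempty and is cut out of $Z_p$ by $j$ equations, $c\le j$. Since $Z_p\not\subset L$, condition (A2) gives an admissible pair $(Z',\delta_p+c)$ with $Z'\subset Z_p\cap L$. Put $j'=\dim V_p-\dim\langle Z'\rangle$, so that $j'\ge j\ge1$. Substituting this pair at $p$ gives a new configuration, with lattice $\Lambda'$ and value $\Phi'$. The number $\kappa_p$ is replaced by $\kappa_p+c-j'$, so
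\begin{equation}\label{eqn-ratio}
\frac{\Phi'}{\Phi}=\frac{\nu(\Lambda')}{\nu(\Lambda)}\,p^{K(j'-c)} .
\end{equation}
We draw two conclusions.

\smallskip
\noindent\emph{(i) For every such $L$ we have $c\ge(1-\theta)j$.} Otherwise $j'-c>\theta j'$. As $[\Lambda:\Lambda']\le p^{j'}$, Lemma \ref{lem-lattice} and \eqref{eqn-ratio} give $\Phi'/\Phi\ge2^{-n}p^{(K\theta-1)j'}>1$, contrary to maximality.

\smallskip
\noindent\emph{(ii) The reduction of $\Gamma$ modulo $p$ spans $V_p$.} Otherwise, let $L$ be its span and put $\Lambda_L=\{x\in\Lambda:x\bmod p\in L\}$. Then $\nu(\Lambda_L)=\nu(\Lambda)$ and $[\Lambda_L:\Lambda']\le p^{j'-j}$. If $j'>j$, then Lemma \ref{lem-lattice}, \eqref{eqn-ratio} and $c\le j$ give $\Phi'/\Phi\ge2^{-n}p^{(K-1)(j'-j)}>1$. If $j'=j$, then $\Lambda'=\Lambda_L$ and $\Phi'\ge\Phi$, while $\dim Z'<\dim Z_p$. Both cases contradict the choice of the configuration.

\smallskip
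Let $N$ be the rank of $\Gamma$. Since $\Gamma$ contains $N$ independent vectors of norm at most $R$, it has a basis $v_1,\dots,v_N$ with $|v_i|\le NR$ \cite[Chapter V, Lemma 8]{Cas}. By (ii), the map $\pi_p\colon\A^N\to V_p$ given by $y\mapsto\sum y_iv_i$ is surjective. Put $\widetilde Z_p=\pi_p^{-1}(Z_p)$. This is a cone of complexity at most $2^n$ which maps into $X_p$. It is isomorphic to $Z_p\times\ker\pi_p$, hence irreducible.

Finally, let $L\subset\A^N$ be a subspace over $\F_p$. Let $j_1$ be the codimension of $\pi_p(L)$ in $V_p$, and let $j_2$ be the codimension of $L\cap\ker\pi_p$ in $\ker\pi_p$. Then $\codim L=j_1+j_2$, and by (i),
$$\dim\widetilde Z_p-\dim(\widetilde Z_p\cap L)=\dim Z_p-\dim\bigl(Z_p\cap\pi_p(L)\bigr)+j_2\ge(1-\theta)j_1+j_2 .$$
So $\widetilde Z_p$ is $\theta$-transverse.
\end{proof}

\subsection{The number of variables}

\begin{theorem}\label{thm-small}
Let $0<\eps<1/2$ and $n>2D/\eps^2$. For every $m\ge1$, the system \eqref{eqn-system} has a solution $x\in\Z^n$ with $0<|x|\le C(D,\eps)\,m^{1/2+\eps}$.
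\end{theorem}

\begin{proof}
Setting the extra variables equal to zero, we may assume $n=\lfloor2D/\eps^2\rfloor+1$. Take $\theta=\eps$. The hypothesis says that $(1+\theta)/2+D/(\theta n)<1/2+\eps$. So we can choose $\beta>(1+\theta)/2$ and $K>1/\theta$, depending only on $D$ and $\eps$, with
$$\beta+KD/n\le1/2+\eps .$$
In particular $\beta<1$. Let $p_3$ be the largest of $p_2$ and the constants $p_1$ of Theorem \ref{thm-cubes} for $M=2^n$ and $1\le N\le n$. Write $m=ab^2c$ with $ac$ squarefree, where the prime factors of $a$ exceed $p_3$ and those of $c$ do not. Then $c$ is bounded in terms of $D$ and $\eps$.

Take $v_1,\dots,v_N$ and $\widetilde Z_p$ from Proposition \ref{prop-choice}. Apply Theorem \ref{thm-cubes} to the cube $[1,1+C_1a^\beta]^N$. We obtain a nonzero $y\in\Z^N$ with $|y|\ll a^\beta$ which lies on $\widetilde Z_p$ for all $p\mid a$. The vector $v=\sum y_iv_i$ is a nonzero element of $\Lambda_0$, and $a\mid F_i(v)$ whenever $d_i\ge2$.

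Put $x=bc\,v$. The linear congruences hold because $x\in\Lambda_0$. If $d_i\ge2$, then $F_i(x)=(bc)^{d_i}F_i(v)$ is divisible by $b^2c\cdot a=m$. Since $\beta>1/2$,
$$0<|x|\ll b\,a^\beta m^{KD/n}\le m^{\beta+KD/n}\le m^{1/2+\eps}.\qedhere$$
\end{proof}

\begin{example}\label{ex-lower}
Fix $\mathbf d$ and $n$, and let $m=p$ be a large prime. Put $T=\frac13p^{\min(1,D/n)}$, and choose $D$ linear forms on $\F_p^n$ independently and uniformly at random. There are fewer than $(3T)^n\le p^D$ integer vectors with $0<|x|\le T$. Each is nonzero modulo $p$, so it is a common zero of the linear forms with probability $p^{-D}$. Hence for some choice none of them is a common zero.

Divide these linear forms into groups of sizes $d_1,\dots,d_r$. Substitute the $i$-th group into the norm form of $\F_{p^{d_i}}/\F_p$, and lift the result to a form $F_i$ over $\Z$. A norm form has only the trivial zero, so every nonzero solution of \eqref{eqn-system} has $|x|>T$. Letting $p\to\infty$, an exponent $1/2+\eps<1$ is possible only if $D/n\le1/2+\eps$. Together with Theorem \ref{thm-small}, this proves \eqref{eqn-two-sided}.
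\end{example}

\end{document}
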